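\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Hydrostatic limit of self-gravitating Coulomb matter\\ and the maximal radius of cold bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\textit{Abstract:} We study the ground state of $N$ nuclei and $ZN$ electrons interacting through Coulomb and Newton forces, when the gravitational coupling $G$ tends to zero and $NG^{3/2}\to M\in(0,\infty)$. This is the scale of planets, where chemistry and gravity contribute comparable energies. We prove that the energy and the distribution of the nuclei converge to those of a body in hydrostatic equilibrium, with the exact equation of state of Coulomb matter. We then prove Kothari's prediction that cold bodies have a maximal size. For static nuclei, the limiting radius is at most $CG^{-1/2}$ with $C$ independent of $M$. For quantum nuclei with electron-to-nucleus mass ratio $\kappa$, the same holds for all $M\ge\kappa^3$. The existence of a solid or liquid phase is not assumed. The main new estimate says that confining matter at density $\rho$ costs at most $C(\rho+\kappa\rho^{2/3})$ per atom.

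\section{Introduction}

\subsection{The hydrostatic asymptotics}

Let $Z\ge1$ be an integer. Consider $K$ nuclei of charge $Z$ at $X_1,\dots,X_K\in\R^3$ and $n$ electrons of charge $-1$ at $x_1,\dots,x_n\in\R^3$. Their gravitational masses $m_+>0$ and $m_-\ge0$ are normalized by $m_++Zm_-=1$. When the species does not matter, we write $z_i,q_i,m_i$ for positions, charges and masses. Set $H=T+V$, where
\begin{gather*}
T=T_e-\kappa\sum_k\Delta_{X_k},\qquad T_e=-\sum_i\Delta_{x_i},\\
V=\sum_{i<j}\frac{q_iq_j}{|z_i-z_j|},\qquad W=\sum_{i<j}\frac{m_im_j}{|z_i-z_j|}.
\end{gather*}
Here $\kappa\in[0,1]$ is the ratio of the inertial masses. The value $\kappa=0$ gives the Born--Oppenheimer model, with optimized nuclear positions. Electrons are fermions of spin $1/2$. Nuclei are bosons or fermions with finitely many spin states. A \emph{pure state} is a normalized $H^1$ function with these symmetries. We are interested in
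\[
E(N,G):=\inf\{\av{H-GW}_\psi:\ \psi\text{ a pure state with }K=N,\ n=ZN\}.
\]

Let $E_R(N)$ be the same infimum with $G=0$ and all particles in the ball $B_R$. The equation of state of cold matter is given by the Lieb--Lebowitz limit
\begin{equation}\label{LL}
e(\rho):=\lim_{R\to\infty,\ N/|B_R|\to\rho}\frac{E_R(N)}{|B_R|},\qquad e(0):=0 .
\end{equation}
Write $D(\mu)=\frac12\iint|x-y|^{-1}d\mu(x)d\mu(y)$. We will show that, as $G\to0$ and $NG^{3/2}\to M$,
\begin{equation}\label{headline}
G^{3/2}E(N,G)\longrightarrow\min\Big\{\int e(\rho(x))\,dx-D(\rho):\ \rho\ge0,\ \int\rho=M\Big\},
\end{equation}
and that the minimizers describe the nuclei on the length scale $G^{-1/2}$. For hydrogen $G\approx 8\cdot10^{-37}$, so $G^{-3/2}$ and $G^{-1/2}$ are of the order of the particle number and the radius of Jupiter.

Kothari \cite{Ko} predicted in the 1930s that no cold body can be much larger than this, whatever its mass. Our second goal is to derive that prediction from the Hamiltonian.

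\subsection{Comments on the techniques}

\subsubsection{Why the exponent two is needed}
Suppose that $e(\rho)$ were a linear function plus $\rho^\gamma$, with $\gamma>4/3$. By scaling, the radius of the minimizer in \eqref{headline} would be proportional to $M^{(\gamma-2)/(3\gamma-4)}$; see for instance \cite{Ch}. This stays bounded as $M\to0$ only if $\gamma\ge2$. In particular it is unbounded for the Fermi gas, which has $\gamma=5/3$. The usual argument for a maximal radius avoids the issue by assuming that matter at zero pressure has a positive density. To our knowledge this has not been proved. We instead obtain the exponent $2$ without knowing which molecules, chains or solids minimize the energy.

\subsubsection{Origin of the tools}
We localize the Coulomb interaction by averaging over balls of many sizes, with a positive definite remainder. This idea is due to Fefferman \cite{Fe} and was extended by Gregg \cite{Gr} and by Cotar and Petrache \cite{CP}. Related inequalities appear in \cite{CLY,GS}. Our distribution of radii comes from the Fefferman--de la Llave formula \cite{FL,HS} for the Yukawa potential. The use of random rotations and ball packings goes back to \cite{LL}, and that of potential theory to move electrons goes back to Baxter \cite{Ba}. Antisymmetrization by means of disjoint supports is also standard, see \cite{Le}. The new steps are in Section \ref{sec:dilute}.

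\subsection{Relation to earlier work}
The two ends of the mass range have been studied rigorously. Without gravity, Lieb and Lebowitz \cite{LL} constructed the thermodynamic limit, and Hainzl, Lewin and Solovej \cite{HLS} gave a general theory that includes classical nuclei. For very large masses, L\'evy-Leblond \cite{LeL} proved the $N^{7/3}$ law and identified the crossover scale $N\sim G^{-3/2}$. Hertel, Narnhofer and Thirring \cite{HNT} derived Thomas--Fermi theory for fermions with Coulomb and Newton forces, and Lieb and Yau \cite{LY} derived Chandrasekhar's theory. In those limits the pressure is that of a free Fermi gas.

In the intermediate regime, Zapolsky and Salpeter \cite{ZS} computed maximal radii numerically from an approximate equation of state. Variational problems like \eqref{headline}, with a prescribed function $e$, are treated in \cite{AB,Li}. We know of no earlier derivation of \eqref{headline}, or of a maximal radius, from the many-body problem.

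\subsection{Scope of the results and open questions}
We treat zero temperature and one species of nuclei. The limit $G\to0$ is taken at fixed $M$, and the radius bounds are then uniform in $M$. They locate all but $o(N)$ of the nuclei. The constants are not optimized.

For $\kappa>0$ our radius bound grows when $M\ll\kappa^3$. Such growth is what one would expect if dilute matter were a gas of fermionic molecules, a possibility that we do not exclude. We also leave open whether the radius is of order $M^{1/3}$ for small $M$.

\subsection{Main results}
Let $e_0:=\inf_{N\ge1}E(N,0)/N$ be the lowest energy per atom, and put
\[
f(\rho):=e(\rho)-e_0\rho,\qquad P(\mu):=\sup_{\rho\ge0}\,(\mu\rho-f(\rho)),\qquad \cF(\rho):=\int f(\rho)-D(\rho).
\]
Let $F(M)$ be the infimum of $\cF$ over nonnegative $\rho\in L^1\cap L^{5/3}$ of mass $M$. Let $\mathcal M(M)$ be the set of minimizers. Distances between measures are taken in the bounded Lipschitz metric.

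\begin{theorem}[Hydrostatic limit]\label{thm:limit}
Fix $Z$, $\kappa$, $m_\pm$ and $M>0$. Let $L=G^{-1/2}\to\infty$ and $N/L^3\to M$.
\begin{itemize}
\item[(a)] We have $L^{-3}E(N,G)\to e_0M+F(M)$, and $\mathcal M(M)\neq\emptyset$.
\item[(b)] Let $\psi_L$ be admissible for $E(N,G)$, with $\av{H-GW}_{\psi_L}\le E(N,G)+o(L^3)$. Then the distance from $\mu_L:=L^{-3}\sum_k\delta_{X_k/L}$ to $\mathcal M(M)$ tends to zero in probability under $|\psi_L|^2$.
\item[(c)] Up to translation, each $\rho\in\mathcal M(M)$ is bounded, radial and nonincreasing, and its support is a ball of finite radius $\mathcal R(\rho)$. With $U=\rho*|x|^{-1}$, there is $\lambda>0$ such that $U-\lambda\in\partial f(\rho)$ almost everywhere. The pressure $p=P(U-\lambda)$ satisfies $\nabla p=\rho\nabla U$.
\end{itemize}
\end{theorem}

\begin{theorem}[Maximal radius]\label{thm:radius}
There are $c,C>0$, depending only on $Z$, such that for all $\kappa\in[0,1]$, $M>0$ and $\rho\in\mathcal M(M)$,
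\[
c\min\{M^{1/3},M^{-1/3}\}\le\mathcal R(\rho)\le C\min\{M^{-1/3},\,1+\kappa M^{-1/3}\}.
\]
\end{theorem}

\begin{remark}
Together the theorems give a constant $R_*(Z)$ with the following property. For every $M>0$ with $M\ge\kappa^3$, with probability tending to one, all but $o(N)$ nuclei lie in some ball of radius $R_*G^{-1/2}$. For static nuclei this covers every $M>0$. The lower bound at $M=1$ shows that the order $G^{-1/2}$ is attained.
\end{remark}

Both theorems rely on the following estimate, which does not involve gravity.

\begin{proposition}[Energy of dilute matter]\label{prop:dilute}
There is $C$, depending only on $Z$, such that for all $\kappa\in[0,1]$ and $\rho\ge0$,
\[
0\le f(\rho)\le C\min\{\rho^{5/3},\ \rho^2+\kappa\rho^{5/3}\}.
\]
\end{proposition}

\subsection{Strategy of the proofs}
\subsubsection*{Matching bounds for the energy}
For the upper bound we fill disjoint balls with neutral matter and use Newton's theorem. For the lower bound we localize to random balls. The positive definite part of the kernel forces these pieces to be almost neutral on average, so their energy is bounded below by $e$.

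\subsubsection*{Superposing clusters}
We take a neutral cluster whose energy per atom is close to $e_0$ and scatter independent copies of it at density $\rho$. The copies may overlap, but their mean Coulomb interaction is a surface term. We restore the Pauli principle without changing the law of the positions. For $\kappa=0$ the cost per atom is $O(\rho)$, provided that the mean distance from an electron to the nuclei of its cluster is bounded.

\subsubsection*{Excluding distant electrons}
An electron far from the nuclei can be spread over an even larger region without raising the Coulomb energy. After superposition such electrons can be arranged to avoid one another. If they were numerous, this would bring the energy per atom below $e_0$, which is impossible.

\subsubsection*{Plan of the paper}
Section \ref{sec:prelim} collects a priori bounds. Sections \ref{sec:upper} and \ref{sec:lower} prove parts (a) and (b) of Theorem \ref{thm:limit}. Section \ref{sec:dilute} proves Proposition \ref{prop:dilute}, using only Section \ref{sec:prelim} and Proposition \ref{prop:TL}, and then deduces the remaining statements. The appendices contain a Fourier estimate and a compactness lemma.

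\section{Preliminaries and notation}\label{sec:prelim}

A \emph{state} is a random pure state, possibly with random $K$ and $n$, and $\av{\cdot}$ includes this randomness. We write $\cN=K+n$ and $Q=ZK-n$. Constants depend only on $Z$, except that in Sections \ref{sec:upper} and \ref{sec:lower} they may also depend on $M$. Pure states supported in disjoint regions are combined by taking their (anti)symmetrized product. There are then no exchange terms.

We use two standard inequalities, both proved in \cite{LS}. The Lieb--Thirring inequality states that, for $v\ge0$ and $t>0$,
\begin{equation}\label{LT}
\sum_iv(x_i)\le tT_e+Ct^{-3/2}\int v^{5/2}.
\end{equation}
Baxter's inequality \cite{Ba} states that, for every real $Z>0$,
\begin{equation}\label{Baxter}
V\ge-(2Z+1)\sum_i\operatorname{dist}(x_i,\{X_k\})^{-1}.
\end{equation}

Let $\pi_\ell$ be the law of $\ell t/2$, where $t>0$ has density $\frac13t(1+t)e^{-t}$. Then
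\begin{equation}\label{balls}
\int\frac{1_{B_R}*1_{B_R}(x)}{|B_R|}\,d\pi_\ell(R)=e^{-|x|/\ell},\qquad \int\frac{d\pi_\ell(R)}R=\frac4{3\ell}.
\end{equation}
Indeed, for $\ell=1$ and $r=|x|$ the first integrand is $(1-\frac{3r}{2t}+\frac{r^3}{2t^3})1_{r\le t}$. Both sides of the first identity vanish at infinity and have second derivative $e^{-r}$.

Let $V_\ell,W_\ell$ be obtained from $V,W$ by replacing $|x|^{-1}$ with $Y_\ell(x)=e^{-|x|/\ell}/|x|$. The difference $w_\ell=|x|^{-1}-Y_\ell$ is $\ell^{-2}$-Lipschitz, satisfies $0\le w_\ell\le w_\ell(0)=1/\ell$, and has Fourier transform $4\pi k^{-2}(1+\ell^2k^2)^{-1}$. Hence
\begin{equation}\label{Phi}
\Phi_\ell:=\frac12\sum_{i,j}q_iq_jw_\ell(z_i-z_j)=V-V_\ell+\frac1{2\ell}\sum_iq_i^2\ \ge0 .
\end{equation}
Apply \eqref{Baxter} to the particles in each ball and average using \eqref{balls}. This shows that \eqref{Baxter} also holds for $V_\ell$. By \eqref{LT},
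\begin{equation}\label{stab}
\tfrac12T_e+V_\ell\ge-C\cN\qquad(0<\ell\le\infty).
\end{equation}

\begin{lemma}\label{lem:excess}
There is $\nu$, with $|e_0|+|\nu|\le C$, such that $\cX:=H-e_0K-\nu Q\ge0$ on all pure states. Moreover, for $\ell\ge1$,
\begin{equation}\label{apriori}
\av T+\av{\Phi_\ell}+|\av{V_\ell}|\le C\av{\cX+\cN}.
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{stab}, $e_0\ge-C$. Let two pure states have charges $Q_+>0>Q_-$, and let $h_\pm$ be their values of $\av H-e_0K$. Placing $|Q_-|$ copies of the first and $Q_+$ copies of the second far apart gives a neutral system. Hence $h_+/Q_+\ge h_-/Q_-$. Choose $\nu$ between the supremum of the right side and the infimum of the left side. Then $\cX\ge0$. Testing on one particle gives $0\le Z\nu\le-e_0$. Finally \eqref{apriori} follows from \eqref{Phi} and \eqref{stab}.
\end{proof}

\begin{lemma}\label{lem:short}
If $\cN\le AL^3$ and $L^{-1}\le\varepsilon\le1$, then $L^{-2}W_{\varepsilon L}\le C_A\varepsilon^{1/5}(\cX+L^3)$. Consequently $\cX-L^{-2}W\ge\frac12\cX-C_AL^3$ for large $L$.
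\end{lemma}
\begin{proof}
Let $V'_\ell$ be $V_\ell$ with the electron charge changed to $-2$. It also satisfies \eqref{stab}. Let $S_\ell=\sum_{i<j}Y_\ell(x_i-x_j)$. For $\ell\ge1$,
\[
W_\ell\le\sum_{i<j}|q_iq_j|Y_\ell(z_i-z_j)=3V_\ell-2V'_\ell+6S_\ell\le C(\cX+\cN)+6S_\ell .
\]
Fixing one electron and applying \eqref{LT} to the others gives $S_\ell\le n(tT_e+Ct^{-3/2}\ell^{1/2})$. Take $\ell=\varepsilon L$ and $t=\varepsilon^{1/5}/L$. For the last claim fix $\varepsilon$ small and use $W-W_{\varepsilon L}\le\cN^2/(\varepsilon L)$.
\end{proof}

We need a probabilistic form of the IMS localization formula. Write $|\nabla J|_\kappa^2=\sum_i|\nabla_{x_i}J|^2+\kappa\sum_k|\nabla_{X_k}J|^2$. Suppose that, given the configuration $z$, each particle independently emits a \emph{report} $\theta_i$ with probability density $j_i(\theta_i;z)^2$. We require the same rule for identical particles, and that $\prod_ij_i$ be bounded and Lipschitz in $z$ for each $\theta$. Let $J_\theta^2$ be the average of $\prod_ij_i(\theta_{\sigma(i)};z)^2$ over the permutations $\sigma$ of identical particles.

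\begin{lemma}\label{lem:IMS}
The state that gives weight $\|J_\theta\psi\|^2d\theta$ to $J_\theta\psi/\|J_\theta\psi\|$ has the same law of positions as $\psi$. Its kinetic energy is at most $\av{T+\sum_i\int|\nabla j_i|^2_\kappa\,d\theta_i}_\psi$.
\end{lemma}
\begin{proof}
The function $J_\theta$ is symmetric and $\int J_\theta^2d\theta=1$. So the kinetic energy increases by $\av{\int|\nabla J_\theta|_\kappa^2d\theta}$. By convexity of $g\mapsto|\nabla\sqrt g|^2$ we may replace $J_\theta$ with $\prod_i j_i$. The cross terms vanish because $\int j_i\nabla j_i\,d\theta_i=0$.
\end{proof}

Fix a smooth radial $\varphi\ge0$ supported in $B_{1/2}$ with $\int\varphi^2=1$, and let $\varphi_s=s^{-3/2}\varphi(\cdot/s)$. Two operations will be used repeatedly.

\emph{Locating the nuclei at resolution $s$.} Each nucleus reports a point $\bar X_k$ with amplitude $\varphi_s(\bar X_k-X_k)$. This costs at most $C\kappa K/s^2$. In each resulting pure state, the nuclei can be matched with the fixed points $\bar X_k$ within distance $s$.

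\emph{Removing particle $i$ with probability $\sin^2\vartheta_i$.} For each set $A$ of particles form $\psi\prod_{i\in A}\sin\vartheta_i\prod_{i\notin A}\cos\vartheta_i$. The kinetic energies of these functions add up to $\av{T+\sum_i|\nabla\vartheta_i|_\kappa^2}$. Then freeze the variables in $A$ at random values drawn from their marginal law. This gives a state of the other particles and discards the kinetic energy of $A$. The frozen and remaining positions together have the original law.

\section{Optimal upper bound}\label{sec:upper}

\subsection{The bulk energy}
We need \eqref{LL} together with its grand-canonical version, and we include a proof along the lines of \cite{LL}. Let $e_R(\rho,q)$ be the infimum of $\av H/|B_R|$ over states supported in $B_R$ with $\av K=\rho|B_R|$ and $\av Q=q|B_R|$. This function is finite and convex, hence continuous, on $\{\rho>0,\ q<Z\rho\}$.

\begin{proposition}\label{prop:TL}
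The limit \eqref{LL} exists, and $e_R(\cdot,0)\to e$ locally uniformly on $(0,\infty)$. The function $f$ is convex and nonnegative, and
\begin{equation}\label{crude}
c\rho^{5/3}-C\rho\le f(\rho)\le C(\rho+\rho^{5/3}).
\end{equation}
\end{proposition}
\begin{proof}
A neutral atom fits in a ball of radius $r$ with energy at most $C(1+r^{-2})$. By Newton's theorem, independently and uniformly rotated neutral systems in disjoint balls have zero mean interaction. Thus the convex functions $e_R(\cdot,0)$, $R\ge1$, are locally uniformly bounded, and so locally equi-Lipschitz. Put $\underline e(\rho)=\liminf_R e_R(\rho,0)$. Since $E_R(N)/|B_R|\ge e_R(\rho,0)-o(1)$, both convergence statements follow once we prove $\limsup E_R(N)/|B_R|\le\underline e(\rho)$.

We use the Swiss cheese lemma of \cite{LL}, in the form given in \cite[Lemma 4.2]{CP}: if $r_{j+1}>Cr_j$, every large enough cube contains disjoint balls with radii among $r_1,\dots,r_J$ that cover a fraction at least $J/(J+C)$ of it. Given $\varepsilon>0$, there is therefore a periodic packing of density at least $1-\varepsilon$ with finitely many radii $r$, all satisfying $e_r(\rho,0)<\underline e(\rho)+\varepsilon$.

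For each radius choose a finite mixture of pure states in $B_r$ with rational weights, mean charge zero, energy density below $\underline e(\rho)+2\varepsilon$, and nuclear density within $\varepsilon\rho$ of $\rho$. This is possible by Carath\'eodory's theorem and because the charge constraint has integer coefficients.

Consider the balls contained in $B_{(1-\varepsilon)R}$. After discarding a bounded number of them, assign the pure states to the balls of each radius in the exact proportions, by a uniform random permutation. Rotate each independently. The total system is neutral and has $N'$ nuclei, with $0\le N-N'\le C\varepsilon N$ for large $R$. Two balls with charges $Q,Q'$ and centers $y,y'$ have mean interaction $\mathbb E[QQ']/|y-y'|$. This is zero for different radii. It is nonpositive for equal radii, because those charges are exchangeable and sum to zero. The missing atoms fit in disjoint balls of radius $c\rho^{-1/3}$ in $B_R\setminus B_{(1-\varepsilon)R}$, at cost $C_\rho\varepsilon N$. Letting $\varepsilon\to0$ proves the claim.

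Convexity passes to the limit, and $f\ge0$ by the definition of $e_0$. The upper bound in \eqref{crude} comes from single atoms in disjoint balls. The lower bound follows from \eqref{stab} and from $T_e\ge cn^{5/3}|B_R|^{-2/3}$, a consequence of \eqref{LT}.
\end{proof}

\subsection{The upper bound with gravity}
\begin{proposition}\label{prop:upper}
In the setting of Theorem \ref{thm:limit}, $\limsup L^{-3}E(N,G)\le e_0M+F(M)$.
\end{proposition}
\begin{proof}
Let $\rho$ be admissible for $F(M)$. Take finitely many disjoint balls $A_j$ with centers $y_j$ and masses $M_j=\int_{A_j}\rho>0$, where $\sum_j M_j<M$. In $LA_j$ put a randomly rotated, almost optimal neutral state with $\lfloor M_jL^3\rfloor$ nuclei. Spread the other particles out far away, at arbitrarily small cost. Newton's theorem gives
\[
\limsup L^{-3}E(N,G)\le\sum_j|A_j|\,e\Big(\frac{M_j}{|A_j|}\Big)-\sum_{j<j'}\frac{M_jM_{j'}}{|y_j-y_{j'}|}.
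\]
By Jensen's inequality the first sum is at most $e_0\sum_j M_j+\int f(\rho)$. By Vitali's theorem we can let the radii tend to zero while $\sum_j M_j\to M$. By Fatou's lemma the lower limit of the second sum is then at least $D(\rho)$.
\end{proof}

\section{Optimal lower bound}\label{sec:lower}

The lower bound rests on the following statement.

\begin{proposition}\label{prop:lower}
Let $\psi_L$ be neutral pure states with $N$ nuclei, where $N/L^3\to M$ and $\av\cX=O(L^3)$. Suppose that the nuclei can be matched with fixed points $\bar X_k$ within distance $\sqrt L$. For $0<\eta<1$ let $\rho_L^\eta(x)=L^{-3}\sum_k\varphi_\eta^2(x-\bar X_k/L)$. Then
\[
\liminf_{\eta\to0}\ \liminf_{L\to\infty}\ \Big(L^{-3}\av{\cX-L^{-2}W}_{\psi_L}-\cF(\rho_L^\eta)\Big)\ge0 .
\]
\end{proposition}

\subsection{Localization to random balls}
Let $\chi_R^2=1_{B_R}*\varphi^2$. By the Cauchy--Schwarz inequality $|\nabla\chi_R|^2\le1_{B_R}*|\nabla\varphi|^2$, and similarly $\sqrt{1-\chi_R^2}$ is Lipschitz. The gradient of $\chi_R$ vanishes at distance more than $1/2$ from $\partial B_R$. Hence $\int|\nabla\chi_R|^2\le C|B_R|/R$ for all $R>0$.

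Let $\psi_{R,y}$ be obtained from $\psi$ by removing each particle with probability $1-\chi_R^2(z_i-y)$ and translating by $-y$. This state is supported in $B_{R+1}$.

\begin{lemma}\label{lem:loc}
For every pure state $\psi$ and $\ell\ge1$,
\[
\int d\pi_\ell(R)\int\frac{dy}{|B_R|}\,\av\cX_{\psi_{R,y}}\le\av\cX_\psi+\frac C\ell\av{\cX+\cN}_\psi .
\]
\end{lemma}
\begin{proof}
The integration reproduces $K$ and $Q$. It increases the kinetic energy by at most $\cN\int|B_R|^{-1}\|\nabla\chi_R\|_2^2\,d\pi_\ell\le C\cN/\ell$. By \eqref{balls} it turns the Coulomb kernel into $\tilde h(x)/|x|$, where $\tilde h=e^{-|\cdot|/\ell}*\varphi^2*\varphi^2$. Lemma \ref{lem:fourier} gives
\[
\tilde h/|x|=Y_\ell-\alpha Y_1-v,\qquad|\alpha|\le C/\ell,\qquad|\hat v|\le C\ell^{-1}\hat w_1 .
\]
The averaged interaction is therefore at most $V_\ell-\alpha V_1+C\ell^{-1}(\Phi_1+\cN)$. We conclude by \eqref{apriori} and by $V_\ell\le V+C\cN/\ell$, which follows from \eqref{Phi}.
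\end{proof}

\subsection{Proof of Proposition \ref{prop:lower}}
\textbf{Step 1.} \emph{Neutrality.} Let $q_L=L^{-3}\sum_i q_i\delta_{z_i/L}$. For fixed $\varepsilon\in(0,1]$, the bound on $\Phi_{\varepsilon L}$ in \eqref{apriori} reads
\begin{equation}\label{neutral}
\Big\langle\iint w_\varepsilon(x-y)\,dq_L(x)dq_L(y)\Big\rangle=O(L^{-2}).
\end{equation}
The Cauchy--Schwarz inequality in Fourier space then gives $\sup_x|\av{q_L*\varphi^2_\eta(x)}|\to0$.

\textbf{Step 2.} \emph{The gravitational energy.} The rescaled mass distribution is $\mu_L-m_-q_L$. Since $w_\varepsilon$ is bounded and positive definite, \eqref{neutral} gives
\[
L^{-5}\av{W-W_{\varepsilon L}}\le\frac12\Big\langle\iint w_\varepsilon\,d\mu_Ld\mu_L\Big\rangle+o(1)\le D(\rho_L^\eta)+C\eta\varepsilon^{-2}+o(1).
\]
The second inequality uses the Lipschitz bound and $w_\varepsilon\le|x|^{-1}$. Take $\varepsilon=\eta^{1/3}$ and apply Lemma \ref{lem:short}. We obtain $L^{-5}\av W\le D(\rho_L^\eta)+O(\eta^{1/15})+o(1)$.

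\textbf{Step 3.} \emph{The internal energy.} Fix $\eta$. It remains to show that
\begin{equation}\label{internal}
L^{-3}\av\cX\ge\int f(\rho_L^\eta)-o(1).
\end{equation}
Let $\omega_{R,x}$ be the mixture of the states $(\psi_L)_{R,Ly}$ with weights $\varphi_\eta^2(x-y)\,dy$. For fixed $R$, and uniformly in $x$, this state has
\[
\av K=|B_R|\,\rho_L^\eta(x)+o(1),\qquad\av Q=|B_R|\av{q_L*\varphi_\eta^2(x)}_{\psi_L}+o(1)=o(1).
\]
Fix $t,\gamma>0$. The set $\Omega_L=\{\rho_L^\eta\ge t\}$ has volume at most $2M/t$ for large $L$, and $\rho^\eta_L\le C\eta^{-3}$. By Proposition \ref{prop:TL} and the continuity of $e_{R+1}$, there is $R_0$ with the following property. For each $R\ge R_0$ and all large $L$,
\[
|B_R|^{-1}\av\cX_{\omega_{R,x}}\ge f(\rho_L^\eta(x))-\gamma\qquad(x\in\Omega_L).
\]
For all other $R$ and $x$ we use $\cX\ge0$. Lemma \ref{lem:loc} and Fatou's lemma in $R$ yield
\[
L^{-3}\av\cX+O(1/\ell)\ge\pi_\ell([R_0,\infty))\int_{\Omega_L}\big(f(\rho_L^\eta)-\gamma\big)-o(1).
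\]
The integral of $f(\rho_L^\eta)$ outside $\Omega_L$ is at most $Ct^{2/3}$, by Proposition \ref{prop:dilute}. Letting $\ell\to\infty$, then $\gamma\to0$, then $t\to0$ proves \eqref{internal}. \qed

\subsection{Proof of Theorem \ref{thm:limit}(a) and (b)}
Minimizers exist by Lemma \ref{lem:compact}. Let $\psi_L$ be as in (b). Locate its nuclei at resolution $\sqrt L$, at cost $O(L^2)$. Let $\Xi_L$ be the value of $L^{-3}\av{\cX-GW}$ in the resulting random pure state. Proposition \ref{prop:upper} gives $\mathbb E\,\Xi_L\le F(M)+o(1)$.

Consider any sequence of outcomes along which $\Xi_L$ is bounded above. By Lemma \ref{lem:short}, Proposition \ref{prop:lower} applies to it. If $\eta_L\to0$ slowly enough, then
\[
\Xi_L\ge\cF(\rho_L^{\eta_L})-o(1)\ge F(M)-o(1),
\]
where the last step uses Lemma \ref{lem:compact}. Thus $\Xi_L\ge F(M)-o(1)$ uniformly in the outcome. This proves (a), and shows that $\Xi_L\to F(M)$ in probability.

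Along any sequence of outcomes with $\Xi_L\to F(M)$, Lemma \ref{lem:compact} shows that the distance from $\rho_L^{\eta_L}$ to $\mathcal M(M)$ tends to zero. The distance from $\mu_L$ to $\rho_L^{\eta_L}$ is $O(\eta_L+L^{-1/2})$. Since locating the nuclei does not change the law of $\mu_L$, part (b) follows. \qed

\section{Dilute matter and the maximal radius}\label{sec:dilute}

\subsection{Restoring the statistics}
Let $\Psi=\bigotimes_b\psi_b$ be a finite tensor product of pure states. We say that the particles of $\psi_b$ have \emph{color} $b$. No symmetry is imposed between different colors. Fix $\Lambda>0$. For each particle, let $d_i$ be the smaller of $\Lambda$ and its distance to the particles of the same species and another color.

Suppose that we are given angles $\vartheta_b(x;X)\in[0,\pi/2]$, symmetric in the nuclei of each color. Assume that they are Lipschitz wherever nuclei of different colors stay a fixed distance apart. Assume also that
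\begin{equation}\label{unique}
\text{for each }(x,X),\text{ at most one color satisfies }\vartheta_b(x;X)<\pi/2 .
\end{equation}
For an electron $i$ of color $b$, write $\vartheta_i=\vartheta_b(x_i;X)$.

\begin{lemma}[Merging]\label{lem:merge}
There is a state, with the full symmetries, whose unordered electron and nuclear positions have the same joint law as in $\Psi$. Its kinetic energy is at most
\[
\Big\langle T+C\kappa\sum_{\rm nuclei}d_k^{-2}+\sum_{\rm electrons}\big(|\nabla\vartheta_i|_\kappa^2+C\,1_{\{\vartheta_i>0\}}d_i^{-2}\big)\Big\rangle_\Psi .
\]
\end{lemma}
\begin{proof}
Fix a smooth normalized $\Gamma\ge0$ in $L^2(\R^3\times\R)$, supported in $B_{1/8}\times(1/8,1/4)$. A particle at $z_i$ that speaks reports a ball $B(y,t)$ with amplitude
\[
d_i^{-2}\,\Gamma\big((y-z_i)/d_i,\ t/d_i\big).
\]
Nuclei always speak. Electron $i$ speaks with probability $\sin^2\vartheta_i$ and is otherwise silent. Apply Lemma \ref{lem:IMS}, treating particles as identical only if they have the same species and color. The full gradient of $d_i$ has norm at most $\sqrt2$, and it involves only variables of the same species. The cost is therefore the stated one.

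Fix an outcome $\theta$ and a configuration with $J_\theta\ne0$. A reported ball contains the particle that reported it, and no particle of the same species and another color. Hence $\theta$ and the uncolored positions determine the colors of all nuclei. They also determine the color of each electron lying in a ball reported by an electron. Every other electron was silent, so its color is determined by \eqref{unique}.

It follows that the images of $J_\theta\Psi$ under permutations giving different colorings are nonzero on disjoint sets. Their gradients vanish almost everywhere outside these sets. Full (anti)symmetrization and normalization therefore preserve both the kinetic energy and the law of the unordered positions.
\end{proof}

\subsection{Superposition of independent clusters}
We measure the distance to the nuclei by
\[
\zeta(x):=\Big(\sum_k|x-X_k|^{-4}\Big)^{-1/4}.
\]
It satisfies $\zeta(x)\le|x-X_k|$ for all $k$, and $|\nabla_x\zeta|\le\sum_k|\nabla_{X_k}\zeta|\le1$. If $\zeta(x)\ge r$, then at most $(t/r)^4$ nuclei lie within distance $t$ of $x$. This last property is the reason for preferring $\zeta$ to the ordinary distance.

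For a state with exactly $K\ge1$ nuclei and at most $ZK$ electrons, put
\begin{gather*}
\beta(r)=\frac1K\av{\#\{i:\zeta(x_i)\ge r\}}\le Z,\\
I(t)=\int_0^t\beta(r)\,dr=\frac1K\Big\langle\sum_i\min\{\zeta(x_i),t\}\Big\rangle .
\end{gather*}
Let $0<\rho\le1$ and let $R$ be large. To \emph{superpose} the state at density $\rho$, take $k=\lfloor\rho|B_R|/K\rfloor$ independent copies. Rotate each uniformly and translate it by a uniform point of $B_R$, all independently. Let $\Theta$ be the continuous function equal to $0$ on $[0,1/2]$, equal to $\pi/2$ on $[1,\infty]$, and affine in between.

\begin{lemma}\label{lem:super}
The copies can be merged at a mean kinetic cost of at most
\[
CkK\big(\kappa\rho^{2/3}+\rho+\rho I(\rho^{-1/3})\big).
\]
\end{lemma}
\begin{proof}
Give each copy its own color. Let $\zeta_b$ be built from the nuclei of color $b$, and $\zeta'_b$ from all the others. Apply Lemma \ref{lem:merge} to each realization, with $\Lambda=\rho^{-1/2}$ and $\vartheta_b=\Theta(\zeta_b/\zeta_b')$. If $\vartheta_b<\pi/2$, then $\zeta_b<\zeta_b'\le\zeta_{b'}$ for all $b'\ne b$. So \eqref{unique} holds. Moreover
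\[
|\nabla\vartheta_b|\le C\zeta_b^{-1}1_{\{\zeta_b\le\zeta'_b\le2\zeta_b\}},
\]
which is bounded when nuclei of different colors stay apart.

Condition on the copy $b$ and on the positions of its particles. The other nuclei and electrons have mean densities at most $\rho$ and $Z\rho$. Thus, for every point $x$, every particle $i$ of color $b$ and every $t>0$,
\begin{gather*}
\mathbb P(\zeta_b'(x)\le t)\le\rho\int\min\{1,t^4|y|^{-4}\}\,dy\le C\rho t^3,\\
\mathbb E\big[d_i^{-2}1_{\{d_i\le t\}}\big]\le\rho+C\rho t .
\end{gather*}
For a nucleus, $t=\rho^{-1/3}$ gives $\mathbb E\,d_i^{-2}\le C\rho^{2/3}$. For an electron, take $t=\min\{\zeta_b(x_i),\rho^{-1/3}\}$. Its cost vanishes outside the event $\{\zeta_b'(x_i)\le2\zeta_b(x_i)\}$, which has probability at most $C\rho t^3$. On this event the cost is at most $Ct^{-2}+Cd_i^{-2}1_{\{d_i\le t\}}$. So the mean cost is at most $C\rho(1+t)$. Summing over the particles proves the lemma.
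\end{proof}

The Coulomb interaction between the copies is negligible if each carries a neutral charge distribution supported in a fixed ball $B_A$. Indeed, let $\bar q$ be the mean charge of a randomly rotated copy. Then $\bar q*1_{B_R}$ is radial, neutral, bounded uniformly in $R$, and supported in the shell $||x|-R|\le A$. Its electric field is bounded and supported in the same shell. The total mean interaction between different copies is therefore
\begin{equation}\label{cross}
k(k-1)|B_R|^{-2}D(\bar q*1_{B_R})=O(R^2).
\end{equation}

From now on $\psi$ is a compactly supported neutral pure state with $K\ge1$ nuclei, and $\varepsilon:=\av H_\psi/K-e_0\ge0$. The functions $\beta$ and $I$ refer to $\psi$. Lemma \ref{lem:super}, \eqref{cross} and \eqref{LL} give
\begin{equation}\label{fbound}
f(\rho)/\rho\le\varepsilon+C\big(\kappa\rho^{2/3}+\rho+\rho I(\rho^{-1/3})\big)\qquad(0<\rho\le1).
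\end{equation}

\subsection{Control of the distant electrons}
\begin{lemma}\label{lem:tail}
There are $r_0$ and $C$, depending only on $Z$, such that for $r\ge r_0$,
\[
\beta(2r)\le Cr^{-9/8}(1+I(r))+C\kappa+r^{9/8}\varepsilon .
\]
\end{lemma}
\begin{proof}
We use the scales
\[
\ell=r^{9/8},\qquad s=r^{5/8},\qquad a=\ell^{1/2}=r^{9/16},\qquad\rho=\ell^{-2}.
\]
For large $r$ they satisfy $1\ll a\ll s\ll r\ll\ell$, and $s\ell^3=r^4$.

\textbf{Step 1.} \emph{Removing the distant electrons.} Locate the nuclei at resolution $s$, obtaining points $\bar X_k$. Then remove electron $i$ with probability $\sin^2\Theta(\zeta(x_i)/2r)$. Let $S$ be the set of frozen positions and $\psi'$ the remaining state. We have $\mathbb E\,\#S\ge K\beta(2r)$ and
\begin{equation}\label{kin}
\av T_{\psi'}\le\av T_\psi+CK\big(\kappa s^{-2}+\beta(r)r^{-2}\big).
\end{equation}
Every $x\in S$ satisfies $\zeta(x)\ge r$. Hence $\sum_k|x-\bar X_k|^{-4}\le16r^{-4}$.

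\textbf{Step 2.} \emph{Replacing them by clouds.} For $x\in S$ let $c_k=4s/|x-\bar X_k|$ if $|x-\bar X_k|\le2\ell$, and $c_k=0$ otherwise. Define
\[
U_x(y)=\min\Big\{\frac1{|y-x|},\ \frac1\ell+\sum_k\frac{c_k}{|y-\bar X_k|}\Big\}.
\]
This is a minimum of superharmonic functions, so it is superharmonic. It equals $|y-x|^{-1}$ outside $B(x,\ell)$. It also equals $|y-x|^{-1}$ on each ball $B(\bar X_k,2s)$, because $|y-x|\ge|x-\bar X_k|/2$ there. Hence $U_x=\sigma_x*|\cdot|^{-1}$ for a probability measure $\sigma_x$. This measure is supported in $\overline{B(x,\ell)}$, at distance at least $s$ from every nucleus. Its self-energy is small:
\begin{equation}\label{self}
2D(\sigma_x)=\int U_x\,d\sigma_x\le\frac1\ell+\sum_kc_kU_x(\bar X_k)\le\frac1\ell+\frac{Cs\ell^2}{r^4}\le\frac C\ell .
\end{equation}

Replace each frozen electron by the charge $-\sigma_x$, without counting the self-energies of these clouds. We have $U_x\le|\cdot-x|^{-1}$ everywhere, with equality at the nuclei. The attraction is thus unchanged and no repulsion increases. The mean Coulomb energy of $\psi'$ together with its clouds is at most $\av V_\psi$.

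\textbf{Step 3.} \emph{Superposing and redistributing.} Superpose $\psi'$ at density $\rho$, moving each copy together with its clouds. Merge the copies of $\psi'$ by Lemma \ref{lem:super}. Removing electrons has not increased $I$. Each copy with its clouds is neutral, so \eqref{cross} applies.

Let $\sigma$ be the sum of all the clouds and $m$ their number, so that $\mathbb E\,m\ge kK\beta(2r)$. Let $A_0\ge1$ be a constant, fixed below. Partition space into cubes of side $\ell/(4A_0)$. For large $R$, at most $CA_0^3|B_R|\ell^{-3}\le CA_0^3kK/\ell$ of them meet the support of $\sigma$.

In each cube $\square$ with $\sigma(\square)\ge1$, take $\lfloor\sigma(\square)\rfloor$ copies of the probability measure $\sigma|_\square/\sigma(\square)$. Each has self-energy at least $A_0/\ell$. What remains of $\sigma$ has integer mass, and we split it into equal probability measures. This gives $\sigma=\sum_{j=1}^m\tau_j$, with probability measures $\tau_j$ and
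\begin{equation}\label{gain}
\sum_jD(\tau_j)\ge\frac{A_0}\ell\Big(m-\frac{CA_0^3kK}\ell\Big).
\end{equation}
Replacing the clouds $\sigma_x$ by the clouds $\tau_j$ leaves their interaction with all particles unchanged. It changes their mutual repulsion by exactly $\sum_xD(\sigma_x)-\sum_jD(\tau_j)$.

\textbf{Step 4.} \emph{Turning the clouds back into electrons.} Let $\xi(y)=(8\pi a^3)^{-1}e^{-|y|/a}$. A direct computation gives
\[
\gamma(y):=\frac1{|y|}-\xi*\frac1{|\cdot|}(y)=e^{-|y|/a}\Big(\frac1{|y|}+\frac1{2a}\Big)\ge4\pi a^2\xi(y),\qquad\int\gamma=8\pi a^2 .
\]
Add $m$ electrons with wave functions $(\tau_j*\xi)^{1/2}$ and arbitrary spin. Since $|\nabla\xi|=\xi/a$, each has kinetic energy at most $1/(4a^2)$.

Apply Lemma \ref{lem:merge} again, with $\Lambda=a$. The state already built gets color $0$ and $\vartheta_0=0$. Each new electron gets its own color $j$ and $\vartheta_j=\pi/2$. The cost is at most $C(\kappa kK+m)/a^2$, plus a potential $C_0\phi$ between each pair of electrons of which at least one is new. Here $\phi(y)=|y|^{-2}1_{\{|y|\le a\}}$ and $C_0$ is a universal constant.

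The function $\xi$ changes by a factor less than $3$ over a distance $a$, so $\phi*\xi\le12\pi a\xi$. Once $a\ge3C_0$, this gives
\[
\big(|\cdot|^{-1}+C_0\phi\big)*\xi\le|\cdot|^{-1}.
\]
Thus the repulsion involving the new electrons, including this extra potential, is at most that of the clouds $\tau_j$.

The smearing by $\xi$ reduces the attraction to the nuclei by $Z\sum_k\sigma*\gamma(X_k)$. We estimate this for each original cloud $\sigma_x$. The nuclei of the other copies are independent of it, and contribute on average at most $8\pi Z\rho a^2\le C/\ell$. The nuclei of its own copy are at distance at least $s$ from its support, and $\zeta(x)\ge r$. Separating those within $2\ell$ of $x$ from the rest, we bound their contribution by
\[
C(\ell/r)^4e^{-s/a}+Cr^{-4}\sup_{t\ge2\ell}t^4e^{-t/(2a)}\le C/\ell ,
\]
since $s/a=r^{1/16}$. Altogether, this step adds at most $C(\kappa kK+\mathbb E\,m)/\ell$ to the mean energy.

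\textbf{Step 5.} \emph{Conclusion.} We have built a mixture of neutral pure states with $kK$ nuclei. Its energy is at least $e_0kK$. Collecting \eqref{kin}, \eqref{self}, \eqref{gain}, \eqref{cross}, Lemma \ref{lem:super} and Step 4, we find
\begin{multline*}
0\le kK\Big[\varepsilon+\frac{C\beta(r)}{r^2}+\frac{C\kappa}\ell+\frac C{\ell^2}\big(A_0^4+I(\ell^{2/3})\big)\Big]\\
+\frac{C_1-A_0}\ell\,\mathbb E\,m+O(R^2),
\end{multline*}
where $C$ and $C_1$ do not depend on $A_0$. Take $A_0=C_1+1$, divide by $kK$, and let $R\to\infty$. Since $\ell^{2/3}\le r$ and $\beta(r)r^{-2}\le I(r)r^{-3}\le I(r)\ell^{-2}$, the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop:dilute}}
For $\rho\ge1$ the claim follows from \eqref{crude}. Let $0<\rho\le1$ and $t=\rho^{-1/3}$. By the definition of $e_0$ and by density, we can choose $\psi$ with $\varepsilon\le t^{-3}$. Then $r^{9/8}\varepsilon\le r^{-9/8}$ for $1\le r\le t$. Using Lemma \ref{lem:tail} for $u\ge2r_0$, and $\beta\le Z$ otherwise, we get
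\[
I'(u)=\beta(u)\le C(1+u)^{-9/8}(1+I(u))+C\kappa\qquad\text{for a.e. }u\in(0,t).
\]
The function $(1+u)^{-9/8}$ is integrable, so Gronwall's lemma gives $I(t)\le C(1+\kappa t)$. Inserting this in \eqref{fbound} yields $f(\rho)\le C(\rho^2+\kappa\rho^{5/3})$. For $\rho\le1$ this implies the full statement. \qed

\subsection{Proof of Theorem \ref{thm:limit}(c) and of Theorem \ref{thm:radius}}
Put $r_M=\min\{M^{-1/3},1+\kappa M^{-1/3}\}$. Testing $\cF$ on a uniform ball of radius $r$ and using Proposition \ref{prop:dilute}, we get
\[
F(M)\le C\min\Big\{\frac{M^{5/3}}{r^2},\ \frac{M^2}{r^3}+\frac{\kappa M^{5/3}}{r^2}\Big\}-\frac{3M^2}{5r}.
\]
Choosing $r$ to be a large multiple of $r_M$ gives
\begin{equation}\label{negative}
F(M)\le-cM^2/r_M<0 .
\end{equation}
On the other hand, \eqref{crude} and the Hardy--Littlewood--Sobolev inequality show that every $\rho$ of mass $M$ satisfies
\begin{equation}\label{coercive}
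\cF(\rho)\ge c\int\rho^{5/3}-CM-CM^{7/6}\Big(\int\rho^{5/3}\Big)^{1/2}.
\end{equation}

Let $\rho\in\mathcal M(M)$. Symmetric decreasing rearrangement preserves $\int f(\rho)$. It strictly increases $D(\rho)$ unless $\rho$ is a translate of its rearrangement \cite[Theorem 3.9]{LiLo}. So we may assume that $\rho$ is radial and nonincreasing. Its potential $U$ is bounded, because $\rho\in L^1\cap L^{5/3}$.

Since $D$ is convex, $\rho$ also minimizes the convex functional $\tilde\rho\mapsto\int(f(\tilde\rho)-U\tilde\rho)$ at mass $M$. The infimum of this functional is a finite convex function of the mass. Let $-\lambda$ be a subgradient at $M$. Then $\rho$ minimizes $\int(f(\tilde\rho)-(U-\lambda)\tilde\rho)$ without constraint, and hence pointwise:
\begin{equation}\label{EL}
f(\rho)+P(U-\lambda)=(U-\lambda)\rho\qquad\text{a.e.}
\end{equation}
In particular $\rho$ is bounded, $U$ is $C^1$, and $p=P(U-\lambda)$ is integrable and Lipschitz.

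Let $m(r)$ be the mass in $B_r$. Then $U'(r)=-m(r)/r^2<0$. Hence $\rho=P'(U-\lambda)$ almost everywhere, and $\nabla p=\rho\nabla U$. Multiplying by $x$ and integrating by parts gives
\[
3\int p=\int\rho(x)\frac{m(|x|)}{|x|}\,dx=D(\rho).
\]
Integrating \eqref{EL} now yields
\[
\lambda M=\tfrac53D(\rho)-\int f(\rho)\ge\tfrac53|F(M)|>0 .
\]
The left side of \eqref{EL} is nonnegative, so $\rho=0$ where $U<\lambda$. By Newton's theorem $U(x)\le M/|x|$. With \eqref{negative} we conclude that
\[
\mathcal R(\rho)\le\frac M\lambda\le\frac{3M^2}{5|F(M)|}\le Cr_M .
\]
Finally, H\"older's inequality, \eqref{negative} and \eqref{coercive} give
\[
cM^{5/3}\mathcal R(\rho)^{-2}\le\int\rho^{5/3}\le C(M+M^{7/3}),
\]
which is the lower bound on $\mathcal R(\rho)$. \qed

\appendix
\section{Fourier bound for the smoothing error}
\begin{lemma}\label{lem:fourier}
Let $\ell\ge1$, $h=e^{-|\cdot|/\ell}$ and $\tilde h=h*\varphi^2*\varphi^2$. Then $\tilde h/|x|=Y_\ell-\alpha Y_1-v$, with $|\alpha|\le C/\ell$ and $|\hat v|\le C\ell^{-1}\hat w_1$.
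\end{lemma}
\begin{proof}
Regard $u=h-\tilde h$ as a function of $r=|x|$. We claim that
\[
|u^{(j)}(r)|\le C\ell^{-1}(1+r)^{-1-j}\qquad(0\le j\le3).
\]
For $r\le2$ this follows from $\|\nabla h\|_\infty\le1/\ell$, the smoothness of $\varphi$, and the explicit radial derivatives of $h$. For $r\ge2$ it follows from a second order Taylor expansion. Indeed $\varphi^2*\varphi^2$ is an even probability density supported in $B_1$, and $|\nabla^mh|\le C_m\ell^{-1}r^{1-m}$ for $m\ge1$.

Set $\alpha=u(0)$, $g(r)=u(r)-\alpha e^{-r}$ and $v=g/r$. The function $g$ obeys the same bounds, decays exponentially, and vanishes at $0$. Integration by parts gives
\[
\frac{k^2}{4\pi}\hat v(k)=\int_0^\infty g'(r)\cos kr\,dr=-\frac1{k^2}\Big(g''(0)+\int_0^\infty g'''(r)\cos kr\,dr\Big).
\]
The left side is therefore at most $C\ell^{-1}(1+k^2)^{-1}$ in absolute value.
\end{proof}

\section{Compactness for the hydrostatic functional}
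\begin{lemma}\label{lem:compact}
Let $0\le\rho_n\in L^1\cap L^{5/3}$ and $\int\rho_n\to M>0$. Then $\liminf\cF(\rho_n)\ge F(M)$. If $\cF(\rho_n)\to F(M)$, then a subsequence converges, after translations and in the bounded Lipschitz metric, to an element of $\mathcal M(M)$.
\end{lemma}
\begin{proof}
We may assume that $\cF(\rho_n)$ is bounded above. By \eqref{coercive}, $\rho_n$ is bounded in $L^{5/3}$, and both terms of $\cF(\rho_n)$ are bounded. Replacing $\rho$ by $\rho(\cdot/t)$ multiplies the mass and $\int f(\rho)$ by $t^3$, and $D(\rho)$ by $t^5$. Taking $t\to1$ reduces the lemma to the case $\int\rho_n=M$, and proves the first claim. Taking $t=\theta^{-1/3}$ gives
\[
F(\theta M)\ge\theta^{5/3}F(M)\qquad(0<\theta\le1).
\]

Let $\rho_n$ be minimizing. By the concentration-compactness lemma \cite[Lemma I.1]{Li}, one of three cases occurs along a subsequence.

In the first, $\sup_y\int_{B(y,A)}\rho_n\to0$ for every $A$. The $L^{5/3}$ bound then gives $D(\rho_n)\to0$, contradicting \eqref{negative}.

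In the second, $\rho_n$ splits into its restrictions to two sets whose distance tends to infinity, up to a remainder of vanishing mass. Their masses tend to $\theta M$ and $(1-\theta)M$, with $0<\theta<1$. The potentials are uniformly bounded, so the remainder does not contribute to $D$. This gives $F(M)\ge(\theta^{5/3}+(1-\theta)^{5/3})F(M)$, again contradicting \eqref{negative}.

In the third, translates of $\rho_n$ are tight. A subsequence then converges weakly in $L^1$ and $L^{5/3}$ to some $\rho$ of mass $M$. The part $|x-y|\le t$ of $D(\rho_n)$ is $O(t^{1/5})$ uniformly in $n$, so $D(\rho_n)\to D(\rho)$. Since $f$ is convex, continuous and nonnegative, $\int f$ is weakly lower semicontinuous. Hence $\rho\in\mathcal M(M)$.
\end{proof}

\end{document}
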